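\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Con}[equation]{Conjecture}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\e}{\mathrm{e}}

\title{The gradient conjecture for tame functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Thom's gradient conjecture for functions definable in an arbitrary o-minimal structure, both at finite points and at infinity. Such functions need not be analytic: they may contain the logarithms that appear at singularities of degenerate equations.

In fact, seen from any point, an entire flow line sweeps out an angle bounded by a constant that depends only on the function. The bound survives Dini perturbations, and we give an application to the arrival time of mean curvature flow.
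\end{abstract}

\maketitle

\section{Introduction}

A bounded gradient flow line of a smooth function can spiral forever. For an analytic function it has finite length, by a theorem of Lojasiewicz, \cite{L}. Thom, \cite{T}, conjectured that it also comes into its limit $x_\infty$ from a definite direction, meaning that the secants $\frac{x(t)-x_\infty}{|x(t)-x_\infty|}$ converge. Kurdyka, Mostowski and Parusinski proved this in \cite{KMP}. Arnold, \cite{A}, asked for the stronger property that the unit tangents converge.

Colding and Minicozzi, \cite{CM2}, established both properties for $C^2$ solutions of the {\emph{arrival time equation}}
\begin{align}	\label{e:arrival}
	|\nabla u| \, \operatorname{div} \left( \frac{\nabla u}{|\nabla u|} \right) = -1 \, ,
\end{align}
whose level sets move by mean curvature. They proposed that this reflects a general principle, by which the geometry of analytic functions persists for many degenerate equations after analyticity is lost. Lee and Zhu, \cite{LZ}, removed the $C^2$ assumption at neck singularities and at nondegenerate singularities. By Daniels-Holgate, Hershkovits and Sz\'ekelyhidi, \cite{DHS}, a generic flow has only nondegenerate singularities.

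Analyticity is lost here in a specific way. At a nondegenerate singularity, the arrival time is modeled on
\begin{align}	\label{e:model}
	- \frac{|z|^2}{2m} + \frac{|y|^2}{4 \log (1/|x|)} \, , \qquad x = (z,y) \in \RR^{m+1} \times \RR^k \, ;
\end{align}
see \cite{SX} and Section \ref{s:arrival}. This function has no expansion in powers, but it is tame in the following sense.

An {\emph{o-minimal structure}} is a collection of subsets of the spaces $\RR^n$ that contains the semialgebraic sets, is closed under Boolean operations, products and projections, and whose subsets of $\RR$ are finite unions of points and intervals; see \cite{vD}, \cite{vDM}. Its members are called {\emph{definable}}, as are the maps whose graphs are members. A function is {\emph{tame}} if it is definable in some o-minimal structure. Anything assembled in finitely many steps from polynomials, analytic functions on closed cubes, $\exp$ and $\log$ is tame. So are the Newtonian potentials of bounded semialgebraic sets, \cite{CLR}, and the loss functions of standard neural networks, \cite{DDKL}.

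Kurdyka, \cite{K}, extended Lojasiewicz's theorem to all tame functions. The corresponding extension of Thom's conjecture has remained open; see \cite{KP}, \cite{JT}:

\begin{Con}	\label{c:omin}
If a gradient flow line of a $C^1$ tame function converges, then so do its secants.
\end{Con}

Kurdyka and Parusinski, \cite{KP}, proved this in the plane, and in all dimensions when the structure is polynomially bounded. The latter condition rules out $\log$, $\exp$ and \eqref{e:model}. The version at infinity was known for semialgebraic functions, by Grandjean, \cite{G}, and for losses of homogeneous networks, by Ji and Telgarsky, \cite{JT}. The arguments of \cite{KMP}, \cite{KP} compare the function with a power of the distance, and they need errors that are smaller by a further power. With logarithms there is no such gain.

We prove Conjecture \ref{c:omin} in all dimensions. Moreover, we bound the total angle along the whole flow line:

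\begin{Thm}	\label{t:main}
Let $f$ be a $C^1$ tame function on an open subset of $\RR^n$. There exists $C$ so that if $x(t)$ is any solution of $x' = \nabla f(x)$ and $p$ is any point not on it, then the curve
\begin{align*}
	\frac{x(t) - p}{|x(t) - p|}
\end{align*}
has length at most $C$. A single constant works for all the functions in a definable family.
\end{Thm}

For a polynomial, $C$ depends only on $n$ and the degree. We have not found such a uniform bound in the literature even in this case. The proof does not use \cite{KMP}, so it is also a new proof of Thom's original conjecture.

\begin{Cor}	\label{c:secants}
Let $x(t)$, $t<T\leq \infty$, be a gradient flow line of a $C^1$ tame function $f$. As $t \to T$, it has a limit in $\RR^n \cup \{ \infty \}$. Translate so that the limit is $0$ or $\infty$, and suppose that $x(t) \ne 0$ for $t$ near $T$. Then $\frac{x}{|x|}$ converges, and
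\begin{align}	\label{e:tangents}
	\int^T \left| \, x' \pm |x'| \, \frac{x}{|x|} \, \right| \, \frac{dt}{|x|} < \infty \, ,
\end{align}
with the plus sign at $0$ and the minus sign at $\infty$. If, in addition, $f$ is $C^2$ and $|x| \, |\Hess_f| \leq C \, |\nabla f|$ along the flow line, then the unit tangents converge.
\end{Cor}

The flow line has infinite length for the metric $|dx|/|x|$. By \eqref{e:tangents}, the part where the unit tangent is a definite angle away from the limiting direction has finite length for this metric. Thus, Arnold's property holds off a small exceptional set.

\vskip2mm
A solution of a differential equation is usually only known to be close to a tame function. The next theorem allows for this, and also for functions that are not differentiable. When $f$ is locally Lipschitz, $\nabla f(x)$ will denote the shortest vector in the Clarke subdifferential $\partial f (x)$.

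\begin{Thm}	\label{t:dini}
Let $f$ be locally Lipschitz on an open set $U \subset \RR^n$, and let $\omega : (0,\infty) \to [0,\frac12]$ satisfy $\int_0^\infty \frac{\omega (r)}{r} \, dr < \infty$. Suppose that $f$ and $\omega$ are definable in the same o-minimal structure. There exists $C$ so that if $x(t)$ is a locally absolutely continuous curve in $U \setminus \{ 0 \}$ with
\begin{align}	\label{e:dini}
	|x' - \nabla f(x)| \leq \omega (|x|) \, |\nabla f(x)|
\end{align}
almost everywhere, then $\frac{x}{|x|}$ has length at most $C$.
\end{Thm}

The condition on $\omega$ is sharp. If $J$ is rotation of the plane by a right angle, then a solution of $x' = -x + \omega (|x|) \, Jx$ turns through the angle $\int \frac{\omega (r)}{r} \, dr$.

Theorem \ref{t:dini} covers subgradient flows and flows for H\"older continuous Riemannian metrics. It also applies when $u$ and $\nabla u$ have expansions to all orders in terms $|x|^{\alpha} (\log |x|)^j \phi (x/|x|)$, with $\phi$ analytic. Taking $f$ to be a partial sum shows that the secants converge along each flow line of $u$ that tends to $0$ and has $|\nabla u| \geq |x|^N$ for some $N$. For perturbations of analytic functions, compare Choi and Hung, \cite{CH}.

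The same estimate gives a Lojasiewicz theorem for potentials that depend on time. No sign, smallness or decay is required of the time derivative.

\begin{Thm}	\label{t:time}
Let $f(t,x)$ be a $C^1$ tame function on an open subset of $\RR \times \RR^n$. There exists $C$ so that every solution of $x' = \nabla_x f (t,x)$ with $|x| \leq R$ has length at most $C \, R$.
\end{Thm}

Finally, we return to the arrival time, in any dimension and with no regularity assumption.

\begin{Thm}	\label{t:arrival}
Let $u$ solve \eqref{e:arrival} on a compact domain and vanish on its smooth mean convex boundary. Suppose that a gradient flow line converges to a point $p$ on the lowest critical level of $u$. Then either its secants approach the kernel of $\Hess_u(p)$, or its unit tangents converge.
\end{Thm}

When $u$ is $C^2$, there is just one critical level and the first alternative does not occur; see section $2$ of \cite{CM2}. So this contains the main theorem of \cite{CM2}. We do not prove the conjecture from \cite{CM2} for general solutions: we do not know whether arrival times are close enough to tame functions along flow lines that are tangent to the kernel. Nor do we prove that the exceptional set in \eqref{e:tangents} is empty for every tame function.

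\vskip2mm
The main new ingredient is a comparison between any two points that lie on the same sphere and the same level set. Their radial derivatives agree up to the size of their angular derivatives times a factor that is integrable in $\log r$. This bounds the angular speed of a flow line by a one-form on the plane with coordinates $\log r$ and $f$. The form is not closed, but it is pulled back by a bounded definable map, and Stokes' theorem shows that it is nearly exact. No exponents appear at any stage. The idea of following a definable curve of points with the smallest gradient is taken from Kurdyka, \cite{K}, and D'Acunto and Kurdyka, \cite{DK}; see \cite{DD} for its use with moving sets.

\section{A weighted Lojasiewicz theorem}	\label{s:weight}

In this section, we set up gradient flows on a cylinder, state the estimate behind all of the theorems above, and prove a weighted version of Kurdyka's length bound.

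Fix an o-minimal structure. By \cite{Sp}, we may enlarge it so that $\exp$ is definable. All data are allowed to depend definably on finitely many real parameters, and every construction below is definable in these parameters. The letter $C$, and the phrase {\emph{boundedly many}}, refer to bounds that depend neither on the parameters nor on the flow line. We use the following standard facts, all of which hold uniformly in parameters; see \cite{vD}, \cite{vDM}.
\begin{enumerate}
\item[(D1)] From a definable family of nonempty sets, one can choose points definably.
\item[(D2)] A definable subset of $\RR$ has boundedly many components. After boundedly many points are removed, a definable function on it is $C^1$ and monotone on each remaining interval.
\item[(D3)] A definable map on a subset of $\RR^2$ is $C^2$ away from a definable set with empty interior. Given finitely many definable subsets of $\RR^2$, one can remove boundedly many vertical lines, and cut the remaining strips along boundedly many disjoint definable $C^2$ graphs, so that each graph and each open band is contained in, or disjoint from, each of the given sets.
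\end{enumerate}
By (D2), a definable map $\xi$ on a subset of $\RR$ satisfies
\begin{align}	\label{e:curves}
	\int |\xi'| \leq C \, \sup |\xi| \, , \qquad \int H(\xi) \, |\xi'| \leq C \int_{\RR} H \, ,
\end{align}
where, in the second inequality, $\xi$ is real valued and $H \geq 0$. A {\emph{weight}} is a definable function $H : \RR \to [0,1]$ with $\int H \leq C$.

\subsection{Flows on a cylinder}

Let $B \subset \RR^n$ be the closed unit ball, and let $\Omega \subset \RR \times B$ be a definable set with coordinates $(s,\theta)$. Let $F : \Omega \to \RR$ and $V = (a,b) : \Omega \to \RR \times \RR^n$ be definable. We assume that $V$ is a gradient of $F$ in the following weak sense (cf. \cite{BP}):
\begin{enumerate}
\item[(G)] If $\xi$ is a definable $C^1$ curve in $\Omega$, then $(F \circ \xi)' = V(\xi) \cdot \xi'$ off a finite set.
\end{enumerate}
Fix a weight $\epsilon \leq \frac12$. A {\emph{flow line}} is an absolutely continuous curve $\gamma = (s,\theta) : [0,T] \to \Omega$ for which $c = F \circ \gamma$ is absolutely continuous and, almost everywhere,
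\begin{align}	\label{e:flow}
	\dot c = V \cdot \dot \gamma \quad {\text{ and }} \quad |\dot \gamma - V| \leq \epsilon (s) \, |V| \, .
\end{align}
It follows that
\begin{align}	\label{e:basic}
	\tfrac12 \, |V| \leq |\dot \gamma| \leq 2 \, |V| \quad {\text{ and }} \quad \dot c \geq \tfrac12 \, |V|^2 \, .
\end{align}

\begin{Thm}	\label{t:cyl}
Every flow line satisfies $\int_0^T |\dot \theta| \, dt \leq C$.
\end{Thm}

This will be proven in Section \ref{s:proof}. The full length of a flow line is not bounded, since $s$ can range over all of $\RR$. The next proposition shows that it becomes bounded once it is multiplied by a weight.

\begin{Pro}	\label{p:weight}
If $H$ is a weight, then every flow line satisfies $\int_0^T H(s) \, |V| \, dt \leq C$.
\end{Pro}

\begin{proof}
Introduce a parameter $\eta > 0$ and set
\begin{align*}
	g(c) = \sup \left\{ \frac{H(s)}{|V(s,\theta)|} \ : \ F(s,\theta) = c {\text{ and }} |V(s,\theta)| \geq \eta \right\} \leq \frac{1}{\eta} \, ,
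\end{align*}
with $g(c) = 0$ if there are no such points. Where $g(c)>0$, use (D1) to choose one of these points, $(s_*(c), \theta_* (c))$, at which $H/|V| \geq g/2$. Differentiating $F(s_*,\theta_*) = c$ with (G) gives $1 \leq |V| \, ( |s_*'| + |\theta_*'|)$. Since $H \leq 1$, \eqref{e:curves} gives
\begin{align*}
	\int g \, dc \leq 2 \int H(s_*) \, |s_*'| \, dc + 2 \int |\theta_*'| \, dc \leq C \, .
\end{align*}
Along the flow line, \eqref{e:basic} gives $H \, |V| \leq \eta + g(c) \, |V|^2 \leq \eta + 2 \, g(c) \, \dot c$. As $c$ is nondecreasing, the integral of $H\,|V|$ is at most $\eta \, T + C$. Now let $\eta \to 0$.
\end{proof}

\section{Reducing the main theorems to the cylinder}	\label{s:reduce}

In this section, we deduce Theorems \ref{t:main}, \ref{t:dini} and \ref{t:time}, and Corollary \ref{c:secants}, from Theorem \ref{t:cyl}. We may assume that $n \geq 2$, by adding a variable that $f$ does not depend on.

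We will use the chain rule for a locally Lipschitz definable function $f$, theorem $5.8$ in \cite{DDKL}. It says that along any absolutely continuous curve $x(t)$, for almost every $t$,
\begin{align}	\label{e:chain}
	(f \circ x)' = v \cdot x' \quad {\text{ for all }} v \in \partial f(x) \, .
\end{align}
If the curve is definable, then so is the exceptional set, which is therefore finite. Note also that if $x' \in \partial f (x)$, then \eqref{e:chain} forces $x' = \nabla f(x)$ almost everywhere. Thus, subgradient flows satisfy \eqref{e:dini} with $\omega = 0$.

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:dini}]
Use polar coordinates $x = \e^s \, \theta$ and let
\begin{align*}
	\Omega = \{ (s,\theta) \ : \ |\theta| = 1 {\text{ and }} \e^s \theta \in U \} \, .
\end{align*}
Define $F$, $V = (a,b)$ and $\epsilon$ by
\begin{align*}
	F = f(x) \, , \qquad a \, \theta + b = |x| \, \nabla f (x) {\text{ with }} b \perp \theta \, , \qquad \epsilon (s) = \omega (\e^s) \, .
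\end{align*}
Since $dx = |x| \, (\theta \, ds + d\theta)$, property (G) follows from \eqref{e:chain}. Reparametrize a compact piece of the curve by $d\tau = |x|^{-2} \, dt$, and write a dot for $\frac{d}{d\tau}$. Then $\dot s \, \theta + \dot \theta = |x| \, x'$, so \eqref{e:chain} and \eqref{e:dini} become \eqref{e:flow}. Theorem \ref{t:cyl} bounds the length of $\theta$ independently of the piece, which gives Theorem \ref{t:dini}.

For Theorem \ref{t:main}, take $\omega = 0$ and apply this to $f(\cdot + p)$, regarding $p$ as an additional parameter.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:secants}]
Take polar coordinates around a point that the flow line misses, and apply Proposition \ref{p:weight} with $H = \e^{-|s|}$. This gives $\int \frac{|x'|}{1+|x|^2} \, dt < \infty$, so there is a limit in $\RR^n \cup \{ \infty \}$. After the translation, $\frac{x}{|x|}$ converges by Theorem \ref{t:main}.

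Now take polar coordinates around $0$. Set $\sigma = -1$ if the limit is $0$ and $\sigma = 1$ if it is $\infty$, so that $\sigma s \to \infty$. We claim that
\begin{align}	\label{e:sign}
	\sigma \, a \geq - |b| \quad {\text{ for all $t$ near $T$.}}
\end{align}
Let $c_\infty \leq \infty$ be the limit of $c$. At a time when \eqref{e:sign} fails, $V \ne 0$ and, thus, $c < c_\infty$. If there are such times arbitrarily close to $T$, then (D1) and (D2) give a definable curve $(s,\theta_* (s))$, defined for $\sigma s$ large, on which
\begin{align*}
	\sigma \, a < - |b| \, , \qquad F < c_\infty \, , \qquad F \to c_\infty \, .
\end{align*}
The function $|\theta_*'|$ is definable and integrable, so it tends to zero. By (G), we eventually have $\sigma \, \frac{dF}{ds} \leq \sigma \, a + |b| \, |\theta_*'| < 0$. Hence $F$ decreases as $\sigma s \to \infty$, and it cannot tend to $c_\infty$ from below. This proves \eqref{e:sign}.

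It follows from \eqref{e:sign} that $\big| V - \sigma \, |V| \, (1,0) \big| \leq 3 \, |b|$. Therefore, the integrand in \eqref{e:tangents} is at most three times the speed of $\frac{x}{|x|}$, and \eqref{e:tangents} follows from Theorem \ref{t:main}.

Under the last hypothesis, $\frac{x'}{|x'|}$ and $\frac{x}{|x|}$ are Lipschitz functions of the parameter $\int \frac{|x'|}{|x|} \, dt$, which ranges over a half-line. A Lipschitz function that is integrable on a half-line tends to zero. So $\frac{x'}{|x'|} \pm \frac{x}{|x|} \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:time}]
Replacing $f$ by $R^{-2} f(t, Rx)$, with $R$ as a parameter, we may assume that $R=1$. Fix a compact interval $[t_1,t_2]$, and let $M$ bound $|f_t|$ along the solution on this interval. Given $\Lambda>0$, set
\begin{align*}
	F(s,\theta) = \Lambda \, s + f(s/\Lambda , \theta) \, , \qquad V = \left( \Lambda + f_t/\Lambda \, , \, \nabla_x f \right) \, , \qquad \gamma (t) = (\Lambda \, t , x(t)) \, .
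\end{align*}
Here $V$ is the ordinary gradient of $F$. Let $\epsilon$ equal $(2 + \Lambda \, (t_2 - t_1))^{-1}$ on $[\Lambda t_1 , \Lambda t_2]$ and vanish elsewhere. Then $\epsilon \leq \frac12$ and $\int \epsilon \leq 1$. Along $\gamma$, we have $|\dot \gamma - V| \leq M/\Lambda$ and $|V| \geq \Lambda - M/\Lambda$, so \eqref{e:flow} holds once $\Lambda$ is large. Theorem \ref{t:cyl} bounds the length of $x$ independently of the parameters $R$, $\Lambda$, $t_1$ and $t_2$.
\end{proof}

\section{Comparing points on a level set}	\label{s:compare}

We return to the setting of Theorem \ref{t:cyl}. In this section, we bound $|b|$ along a flow line in terms of the plane curve $(s(t), c(t))$. The next lemma is the key point.

\begin{Lem}	\label{l:two}
There is a weight $h \geq \epsilon$ with the following property. If $h(s) < 1$ and $F(s,\theta_1) = F(s,\theta_2)$, then
\begin{align}	\label{e:two}
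	|a_1 - a_2| \leq h(s) \, \left( |b_1| + |b_2| \right) \, ,
\end{align}
where $(a_i,b_i) = V(s,\theta_i)$.
\end{Lem}

\begin{proof}
Let $h_0(s)$ be the least number in $[0,1]$ that can replace $h(s)$ in \eqref{e:two} for all such pairs, and set $h_0(s) = 1$ if there is none. Where $h_0(s) > 0$, use (D1) to choose $\theta_1(s)$ and $\theta_2(s)$ with $F(s,\theta_1) = F(s,\theta_2)$ and
\begin{align*}
	|a_1 - a_2| > \tfrac12 \, h_0 \, \left( |b_1| + |b_2| \right) \, .
\end{align*}
Differentiating $F(s,\theta_1(s)) = F(s,\theta_2(s))$ with (G) gives
\begin{align*}
	a_1 - a_2 = b_2 \cdot \theta_2' - b_1 \cdot \theta_1'
\end{align*}
off a finite set. Therefore, $h_0 \leq 2 \, (|\theta_1'| + |\theta_2'|)$ there, and $h_0$ is a weight by \eqref{e:curves}. Take $h = \max \{ h_0 , \epsilon \}$.
\end{proof}

Introduce a parameter $\eta > 0$, and call a point of $\Omega$ {\emph{fast}} if
\begin{align}	\label{e:fast}
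	|b| \geq 6 \, h(s) \, |V| \, , \qquad |b| \geq \eta \, , \qquad |F| \leq 1/\eta \, .
\end{align}
The first condition is the important one; the other two only keep the construction finite. Let $G \subset \RR^2$ be the image of the fast points under the map $(s,F)$.

Given $(s,c) \in G$, use (D1) to choose a {\emph{reference point}} $(s, \Theta (s,c))$. This is a fast point with $F=c$ at which $|b|$ is at most twice its infimum over all fast points with the same $s$ and $c$. Write $V_* = (\alpha , \beta)$ for the value of $V$ at the reference point. Thus, $\alpha$ and $\beta$ are functions on $G$, and $|\beta| \geq \eta$. At times when $(s,c) \in G$ along a flow line, define
\begin{align}	\label{e:Q}
	Q = \frac{\dot c - \alpha (s,c) \, \dot s}{|\beta (s,c)|} \, .
\end{align}

\begin{Lem}	\label{l:Q}
Let $\gamma$ be a flow line with $|c| \leq 1/\eta$. At almost every time when $h(s) \leq \frac{1}{12}$,
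\begin{align}
	|b| &\leq 6 \, h \, |V| + \eta && {\text{ if }} (s,c) \notin G \, , \label{e:offG} \\
	|b| &\leq 4 \, Q + 26 \, h \, |V| + \eta && {\text{ if }} (s,c) \in G \, . \label{e:onG}
\end{align}
\end{Lem}

\begin{proof}
If $\gamma(t)$ is not fast, then $|b| \leq 6 \, h \, |V| + \eta$. This gives \eqref{e:offG}.

Suppose that $(s,c) \in G$. By \eqref{e:flow} and \eqref{e:basic}, we have $b \cdot \dot \theta \geq |b|^2 - h \, |V| \, |b|$ and $|\dot s| \leq 2 \, |V|$. Lemma \ref{l:two}, applied to $\gamma(t)$ and its reference point, gives
\begin{align*}
	|\beta| \, Q = b \cdot \dot \theta + (a - \alpha) \, \dot s \geq |b|^2 - h \, |V| \, |b| - 2 \, h \, |V| \, (|b| + |\beta|) \, .
\end{align*}
In other words,
\begin{align}	\label{e:Qlow}
	Q \geq \frac{|b|}{|\beta|} \, \left( |b| - 3 \, h \, |V| \right) - 2 \, h \, |V| \, .
\end{align}
If $\gamma (t)$ is fast, then $|\beta| \leq 2 \, |b|$ and $|b| - 3 \, h \, |V| \geq \frac12 \, |b|$. Hence $Q \geq \frac14 \, |b| - 2 \, h \, |V|$, which gives \eqref{e:onG}.

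If $\gamma (t)$ is not fast, then it suffices to show that
\begin{align}	\label{e:Qneg}
	Q \geq - 5 \, h \, |V| \, .
\end{align}
This follows from \eqref{e:Qlow} if either $|b| \geq 3 \, h \, |V|$ or $|b| \leq |\beta|$. We will rule out the remaining case, where
\begin{align}	\label{e:remain}
	|\beta| < |b| < 3 \, h \, |V| \, .
\end{align}
In that case, Lemma \ref{l:two} gives $|a| \leq |\alpha| + 2 \, h \, |b|$. Since $h \leq \frac{1}{12}$, we get
\begin{align*}
	|V| \leq |\alpha| + (1 + 2h) \, |b| \leq |V_*| + \tfrac12 \, |V| \, ,
\end{align*}
so that $|V| \leq 2 \, |V_*|$. But the reference point is fast, so $|\beta| \geq 6 \, h \, |V_*| \geq 3 \, h \, |V|$. This contradicts \eqref{e:remain}.
\end{proof}

The reference point was chosen among the fast points only, rather than on the whole level set, in order to get \eqref{e:Qneg}. Otherwise $|\beta|$ could be very small, and $Q$ could be very negative while the flow line moves almost in the $s$ direction.

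\section{Proving the estimate on the cylinder}	\label{s:proof}

Because of Lemma \ref{l:Q} and Proposition \ref{p:weight}, it remains to bound the integral of $Q$. We will do this by showing that $Q \, dt$ is close to an exact form.

\subsection{The planar estimate}

Set $e = \beta / |\beta|$ and $\Phi = (e , \Theta) : G \to B \times B$. Differentiate the identity $F(s,\Theta (s,c)) = c$ along horizontal and vertical segments. By (G) and (D3), away from a definable set with empty interior, $\Phi$ is $C^2$ and
\begin{align}	\label{e:form}
	\frac{dc - \alpha \, ds}{|\beta|} = e \cdot d\Theta \, .
\end{align}
Apply (D3) to $G$ and to this exceptional set. We get a set $\Sigma_0 \subset \RR$ of boundedly many points so that the part of $G$ with $s \notin \Sigma_0$ is the disjoint union of boundedly many
\begin{itemize}
\item {\emph{graphs}} $\{ s \in I , \ c = \xi (s) \}$, and
\item {\emph{bands}} $D = \{ s \in I , \ \xi_- (s) < c < \xi_+ (s) \}$.
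\end{itemize}
In each case, $I$ is a component of $\RR \setminus \Sigma_0$. The functions $\xi$ and $\xi_\pm$ are $C^2$, and they are finite because $|c| \leq 1/\eta$ on $G$. On each band, $\Phi$ is $C^2$ and \eqref{e:form} holds. Using (D2) and (G) and enlarging $\Sigma_0$, we can also assume that $\Theta$ is $C^1$ along each graph and that \eqref{e:form} holds along it.

The form \eqref{e:form} may be singular at the edges of a band, so we will stay slightly inside. Given a further parameter $\delta \in (0,\frac12)$, set
\begin{align*}
	\xi_\pm^\delta = \xi_\pm \mp \delta \, (\xi_+ - \xi_-) \quad {\text{ and }} \quad D^\delta = \{ s \in I , \ \xi_-^\delta (s) < c < \xi_+^\delta (s) \} \, .
\end{align*}

\begin{Lem}	\label{l:H}
There are a weight $H \geq h$ and a closed definable set $\Sigma \supset \Sigma_0$ so that $H = 1$ within distance one of $\Sigma$ and, for $s \notin \Sigma$:
\begin{enumerate}
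\item $h(s) \leq \frac{1}{12}$.
\item $\left| \frac{d}{ds} \, \Theta (s , \xi (s)) \right| \leq H(s)$, where $\xi$ is any of the graphs or any of the functions $\xi_\pm^\delta$.
\item On each band, $\dist (\Phi_s , \RR \, \Phi_c) \leq H(s)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Given a band $D$, let $k_D(s)$ be the smaller of $1$ and $\sup_c \dist (\Phi_s , \RR \, \Phi_c)$. Where $k_D (s) > 0$, choose $c_*(s)$ definably so that the distance at $(s,c_*(s))$ is at least $\frac12 \, k_D(s)$. Then, off a finite set,
\begin{align*}
	\left| \frac{d}{ds} \, \Phi (s,c_*(s)) \right| = \left| \Phi_s + c_*' \, \Phi_c \right| \geq \tfrac12 \, k_D (s) \, .
\end{align*}
Since $\Phi$ is bounded, \eqref{e:curves} gives $\int k_D \leq C$.

For $s \notin \Sigma_0$, let $H_0(s)$ be the sum of $12 \, h(s)$, all of the $k_D(s)$, and all of the left-hand sides in (2) that are defined at $s$. By \eqref{e:curves}, we have $\int H_0 \leq C$. Let $\Sigma$ be the closure of $\Sigma_0 \cup \{ H_0 \geq 1 \}$. It has boundedly many components and measure at most $C$. Set $H = 1$ within distance one of $\Sigma$, and $H = H_0$ elsewhere. Then $H$ is a weight. Off $\Sigma$, we have $H_0 < 1$ and $H_0 \leq H$, and this gives (1)--(3).
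\end{proof}

\begin{Pro}	\label{p:stokes}
Let $D$ be a band over $I$. If $(s(t),c(t))$ is an absolutely continuous plane curve on a compact interval $J$, and $s(t) \in I \setminus \Sigma$ throughout, then
\begin{align}	\label{e:stokes}
	\left| \int_{ \{ t \in J \, : \, (s,c) \in D^\delta \} } e \cdot \frac{d}{dt} \, \Theta (s,c) \ dt \right| \leq C + C \int_J H(s) \, |\dot s| \, dt \, .
\end{align}
\end{Pro}

\begin{proof}
Define a $C^1$ function on $D$ by
\begin{align*}
	\psi (s,c) = \int_{\xi_-^\delta (s)}^c e \cdot \Theta_c \ dc \, .
\end{align*}
It need not be definable. However, \eqref{e:curves} gives $\int |\Phi_c| \, dc \leq C$ for each $s$ and, thus, $|\psi| \leq C$. We have $\psi_c = e \cdot \Theta_c$. Differentiating in $s$ and integrating by parts in $c$ gives
\begin{align}	\label{e:psis}
	\psi_s - e \cdot \Theta_s = - \, e (s,\xi_-^\delta) \cdot \frac{d}{ds} \, \Theta (s , \xi_-^\delta (s)) + \int_{\xi_-^\delta (s)}^c \left( e_s \cdot \Theta_c - e_c \cdot \Theta_s \right) dc \, .
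\end{align}
The integrand is a skew form of norm one evaluated on $\Phi_s$ and $\Phi_c$. It does not change when a multiple of $\Phi_c$ is subtracted from $\Phi_s$. So, by (3) in Lemma \ref{l:H}, it is at most $H(s) \, |\Phi_c|$ in absolute value when $s \notin \Sigma$. Using (2) for the first term on the right in \eqref{e:psis}, we conclude that for $s \notin \Sigma$
\begin{align}	\label{e:exact}
	e \cdot d\Theta = d\psi + \kappa \, ds \quad {\text{ with }} \quad |\kappa| \leq C \, H(s) \, .
\end{align}

Let $\bar c (t)$ be the point of the interval $[\xi_-^\delta (s(t)) , \xi_+^\delta (s(t))]$ closest to $c(t)$. The curve $(s , \bar c)$ is absolutely continuous and lies in $D$. By \eqref{e:exact} and the bound for $\psi$, the integral of $e \cdot d\Theta$ over this curve is bounded by the right-hand side of \eqref{e:stokes}.

The two curves agree on the relatively open set of times when $(s,c) \in D^\delta$. At every other time, $(s,\bar c)$ lies on the graph of $\xi_-^\delta$ or $\xi_+^\delta$, and at almost every such time its velocity is tangent to that graph. By (2) in Lemma \ref{l:H}, these times contribute at most $\int_J H(s) \, |\dot s| \, dt$.
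\end{proof}

\subsection{Proof of Theorem \ref{t:cyl}}

Fix a flow line $\gamma$ on $[0,T]$. We first choose the two parameters. Take $\eta$ so small that $|c| \leq 1/\eta$ on $[0,T]$ and $\eta \, T \leq 1$. This determines $G$ and its bands. Let $E$ be the set of times when $(s,c) \in D \setminus D^\delta$ for some band $D$. These sets decrease to the empty set as $\delta \to 0$, and $|b|$ is integrable by \eqref{e:basic}. So we can choose $\delta$ with
\begin{align}	\label{e:E}
	\int_E |b| \, dt \leq 1 \, .
\end{align}
The values of $\eta$ and $\delta$ depend on $\gamma$, but the constants $C$ do not depend on these parameters. Let $H$ and $\Sigma$ be given by Lemma \ref{l:H}. By Proposition \ref{p:weight} and \eqref{e:basic},
\begin{align}	\label{e:Hbound}
	\int_0^T H(s) \, \left( |V| + |\dot s| \right) dt \leq C \, .
\end{align}

Consider the components of the relatively open set $\{ t \in [0,T] : s(t) \notin \Sigma \}$. Call a component {\emph{long}} if $\dist (s,\Sigma) > 1$ somewhere on it. Unless it is all of $[0,T]$, a long component has an endpoint where $s \in \Sigma$. It then contains an interval on which $H(s) = 1$ and $s$ changes by one. By \eqref{e:Hbound}, there are boundedly many long components. At all times outside of them, $H(s) = 1$, so these times contribute at most $C$ to $\int |b| \, dt$, again by \eqref{e:Hbound}.

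Now let $J$ be a compact interval inside a long component. On $J$, the function $s$ stays in one component of $\RR \setminus \Sigma$, and Lemma \ref{l:Q} applies. We divide $J \setminus E$ into three parts.
\begin{itemize}
\item When $(s,c) \notin G$, we have $|b| \leq 6 \, H \, |V| + \eta$ by \eqref{e:offG}.
\item At almost every time when $(s,c)$ lies on one of the graphs $c = \xi(s)$, we have $\dot c = \xi'(s) \, \dot s$. By \eqref{e:form} and (2) in Lemma \ref{l:H}, $|Q| \leq H \, |\dot s|$. Thus, \eqref{e:onG} gives $|b| \leq C \, H \, |V| + \eta$.
\item When $(s,c) \in D^\delta$ for a band $D$, \eqref{e:form} gives $Q = e \cdot \frac{d}{dt} \Theta (s,c)$. We bound $|b|$ by \eqref{e:onG}, and the integral of $Q$ over these times by Proposition \ref{p:stokes}.
\end{itemize}
There are boundedly many bands. Adding up, and using \eqref{e:E} and \eqref{e:Hbound}, gives
\begin{align*}
	\int_J |b| \, dt \leq \int_E |b| \, dt + \eta \, T + C + C \int_J H(s) \, |V| \, dt \leq C \, .
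\end{align*}
Exhausting each long component by such intervals, we get $\int_0^T |b| \, dt \leq C$. Finally, \eqref{e:flow} gives $|\dot \theta| \leq |b| + H(s) \, |V|$, so the theorem follows from \eqref{e:Hbound}. \qed

\section{The arrival time}	\label{s:arrival}

We will now prove Theorem \ref{t:arrival} by comparing $u$ with a tame function. Translate so that $p=0$, and subtract a constant so that $u(0) = 0$.

By \cite{CM1}, $u$ is twice differentiable with bounded Hessian, and there is a splitting $x = (z,y) \in \RR^{m+1} \times \RR^k$, with $m \geq 1$, so that
\begin{align}	\label{e:cyl}
	u = u_0 + o(|x|^2) \quad {\text{ and }} \quad \nabla u = - \frac{z}{m} + o(|x|) \, , \qquad {\text{ where }} u_0 = - \frac{|z|^2}{2m} \, .
\end{align}
The kernel of the Hessian is $\{ z = 0 \}$. Set $\varrho = \sqrt{2m}$. The level sets $\{ u = t \}$ are smooth for $t<0$, and the rescaled hypersurfaces $\e^{\tau/2} \, \{ u = - \e^{-\tau} \}$ converge smoothly on compact sets to the cylinder $|z| = \varrho$. Write them as graphs $|z| = \varrho + v$.

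We use the normal form of Sun and Xue, theorems $1.2$ and $1.3$ in \cite{SX}, restated as theorem $1.1$ in \cite{SX2}. After a rotation of $\RR^k$, there is a possibly empty set $\mathcal{I} \subset \{ 1 , \dots , k \}$ so that, for each $\vartheta < 1$ and each compact subset $K$ of the cylinder,
\begin{align}	\label{e:normal}
	\Big\| \, v - \frac{\varrho}{4\tau} \sum_{i \in \mathcal{I}} (y_i^2 - 2) \, \Big\|_{L^2(K)} = O(\tau^{-1-\vartheta}) \, .
\end{align}
When $k=0$, this follows from Huisken's exponential convergence to the sphere, \cite{H}.

\begin{proof}[Proof of Theorem \ref{t:arrival}]
Fix $\lambda > 0$. By \eqref{e:cyl}, close enough to the origin, $|z|/|y|$ is strictly decreasing along the flow wherever $|z| = \lambda \, |y|$. So a flow line that enters $\{ |z| < \lambda \, |y| \}$ at a late enough time stays there. Consequently, either $|z|/|y| \to 0$, which is the first alternative, or there is $\lambda > 0$ so that the flow line eventually stays in the cone $\{ |z| \geq \lambda \, |y| \}$. Assume the latter.

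Set $L = \log (1/|x|)$. Near the origin in the larger cone $\{ |z| \geq \frac{\lambda}{2} \, |y| \}$, the function $-u$ is comparable to $|x|^2$. Hence $\tau = - \log (-u) = 2L + O(1)$, and the rescaled points stay in a compact set. There, all derivatives of $v$ are bounded, so interpolation turns \eqref{e:normal} into a pointwise bound with error $O(\tau^{-5/3})$. Since $u_0 = u \, (1 + v/\varrho)^2$, it follows that
\begin{align*}
	u = f + O \left( |x|^2 \, L^{-5/3} \right) \, , \qquad {\text{ where }} f = u_0 + \frac{1}{4L} \sum_{i \in \mathcal{I}} \left( y_i^2 + 2 \, u_0 \right) \, .
\end{align*}
The function $f$ is tame and smooth on $\{ 0 < |x| < \frac12 \}$. Smooth convergence of the rescaled flow gives $|\nabla^j u| \leq C_j \, |x|^{2-j}$ in the larger cone, and $f$ satisfies the same bounds. Interpolating once more, we get in the smaller cone that
\begin{align*}
	|\nabla u - \nabla f| \leq C \, |x| \, L^{-3/2} \leq C \, L^{-3/2} \, |\nabla f| \, .
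\end{align*}
Thus, the end of the flow line satisfies \eqref{e:dini}, with $\omega (r) = C \, (\log \frac1r)^{-3/2}$ for small $r$ and $\omega = 0$ otherwise. This $\omega$ is integrable against $\frac{dr}{r}$.

By Theorem \ref{t:dini}, the secants converge to some $(z_\infty , y_\infty)$. The limit lies in the cone, so $z_\infty \ne 0$. Finally, \eqref{e:cyl} shows that the unit tangents converge to $- z_\infty / |z_\infty|$.
\end{proof}

\end{document}
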